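\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Tal}{Tal}

\title{On Talagrand's influence inequality for the bases of a matroid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Talagrand's influence inequality, the Kahn-Kalai-Linial theorem and Friedgut's junta theorem describe the poorly expanding subsets of the hypercube.
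Their known extensions rely on a product structure, a group action, or weak dependence between coordinates.
We prove versions of all three for the bases of an arbitrary matroid, with absolute constants.
\begin{enumerate}
\item Talagrand's $L^1$-$L^2$ inequality holds for real functions on the bases of every matroid.
\item In every basis exchange graph, a set with at most half of the bases and with all influences at most $\tau$ has edge expansion $\Omega(\log(1/\tau))$. This is optimal.
\item A set of bases with average sensitivity $K$ is $\eps$-close to a junta on $2^{O(K^2/\eps^2)}$ elements, and to a decision tree of depth $2^{O(K/\eps)}$.
\end{enumerate}
The main tool is a Bochner inequality for a weighted exchange walk, whose proof uses both the matroid and its dual.
\end{abstract}

\section{Introduction}

Houdr\'e and Tetali~\cite{HT04} carried Talagrand's isoperimetric constant~\cite{Tal93} from the hypercube to a general Markov chain $(V,P,\pi)$, through the quantities
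\[
\varphi_p(S) := \frac{1}{\pi(S)}\sum_{v\in S}\pi(v)\cdot P(v,\overline S)^p
\quad\text{and}\quad
\varphi_p := \min_{S:\,0<\pi(S)\le 1/2}\varphi_p(S).
\]
Here $\varphi_1$ is the conductance, which for reversible chains satisfies Cheeger's inequality $\lambda_2\lesssim\varphi_1\lesssim\sqrt{\lambda_2}$.
Lau and Tjowasi~\cite{LT24} showed that the upper bound remains true for $\varphi_p$ when $p>\frac12$ is fixed, and fails when $p=\frac12$.
Their theorem restricts the chains on which the spectral upper bound can be tight.

This paper is about the companion question: which sets come close to the spectral \emph{lower} bound?
On the hypercube the answer is given by a second inequality of Talagrand.
For a function $u$ on a finite probability space, write
\[
\Tal(u):=\frac{\|u\|_2^2}{1+\log\big(\|u\|_2/\|u\|_1\big)}, \qquad \Tal(0):=0.
\]

\begin{theorem}[\cite{Tal94}]\label{thm:cube}
Every $f:\{0,1\}^n\to\R$ satisfies $\Var(f)\lesssim\sum_{i=1}^n\Tal(\partial_i f)$ under the uniform distribution, where $\partial_i f$ is $f$ minus its average over the $i$-th coordinate.
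\end{theorem}

This contains the theorem of Kahn, Kalai and Linial~\cite{KKL88} that a set with small influences has a large boundary.
Friedgut~\cite{Fri98} proved the related statement that a set with a small boundary essentially depends on few coordinates.
We study these statements on the basis exchange graphs of matroids.
This class includes the hypercube, the Johnson graphs, and the exchange graph on the spanning trees of any graph.

\begin{definition}[Influences in a Matroid]\label{def:inf}
Let $M$ be a matroid with ground set $E$ and set of bases $\B$, and let $\mu$ be the uniform distribution on $\B$.
The basis exchange graph joins $B,B'\in\B$ when $|B\triangle B'|=2$.
For $S\subseteq\B$, let $\delta(S)$ be the set of edges with exactly one end in $S$.
The influence of $e\in E$ and the average sensitivity of $S$ are
\[
\Inf_e(S):=\frac{\big|\{BB'\in\delta(S) : e\in B\triangle B'\}\big|}{|\B|}
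\quad\text{and}\quad
I(S):=\sum_{e\in E}\Inf_e(S)=\frac{2|\delta(S)|}{|\B|}.
\]
\end{definition}

The hypercube is the matroid whose bases pick one element from each of $n$ disjoint pairs, and there $I(S)$ is the usual total influence.
Anari, Liu, Oveis Gharan and Vinzant showed by a spectral argument that every matroid expands as well as the hypercube, as Mihail and Vazirani had conjectured.

\begin{theorem}[\cite{ALOV24}]\label{thm:ALOV}
In every matroid, $|\delta(S)|\ge|S|$ whenever $\mu(S)\le\frac12$.
\end{theorem}

\subsection{Our Results}

Our main result extends Theorem~\ref{thm:cube} to all matroids.
For an independent set $T$, let $N(T)$ be the number of bases that contain $T$, and let
\[
w(T):=1+\log N(T).
\]
Given $f:\B\to\R$ and $e\in B\in\B$, let $\partial_ef(B)$ be $f(B)$ minus the average of $f$ over the bases containing $B-e$, and let
\[
D_ef(B):=w(B-e)\cdot\partial_ef(B).
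\]
Both are defined to be zero when $e\notin B$.

\begin{theorem}\label{thm:main}
For every matroid and every $f:\B\to\R$,
\[
\Var_\mu(f)\le 27\sum_{e\in E}\Tal(D_ef).
\]
\end{theorem}

On the hypercube $w(B-e)=1+\log 2$, and we recover Theorem~\ref{thm:cube}.
In general some unbounded weight is necessary, already in rank one; see Section~\ref{sec:examples}.
The weight is much smaller than the number of ways to exchange $e$, so it disappears when we count boundary edges.

\begin{theorem}\label{thm:KKL}
For every matroid and every $S\subseteq\B$,
\[
\mu(S)\,(1-\mu(S))\le 81\sum_{e\in E}\frac{\Inf_e(S)}{1+\log_+\big(1/\Inf_e(S)\big)}.
\]
In particular, the following hold.
\begin{enumerate}
\item If $\mu(S)\le\frac12$ and all influences are at most $\tau$, then $|\delta(S)|\gtrsim|S|\log(1/\tau)$.
\item Some element has influence $\gtrsim\mu(S)(1-\mu(S))\cdot\frac{\log |E|}{|E|}$.
\item If $\mu(S)\le\frac12$ and $S$ is invariant under a group of automorphisms of $M$ whose orbits on $E$ have size at least $m$, then $|\delta(S)|\gtrsim|S|\log m$.
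\end{enumerate}
\end{theorem}

Consider the walk that crosses each exchange edge with probability $1/\Delta$, where $\Delta$ is the maximum degree.
Theorem~\ref{thm:ALOV} says that $\varphi_1(S)\ge1/\Delta$, and the first item says that $\varphi_1(S)\gtrsim\log(1/\tau)/\Delta$.
Our third result describes the sets of constant measure for which Theorem~\ref{thm:ALOV} is tight up to a constant factor.
We call $S$ and $S'$ \emph{$\eps$-close} if $\mu(S\triangle S')\le\eps$.

\begin{theorem}\label{thm:junta}
Let $K\ge1$ and $0<\eps<1$. In every matroid, a set $S\subseteq\B$ with $I(S)\le K$ is
\begin{enumerate}
\item $\eps$-close to a set whose indicator depends only on $B\cap J$, for some $J\subseteq E$ with $|J|\le 2^{O(K^2/\eps^2)}$;
\item $\eps$-close to a set computed by a decision tree of depth $2^{O(K/\eps)}$, with queries of the form ``is $e\in B$?''.
\end{enumerate}
\end{theorem}

The exponent in the second item has the optimal order in $K$.
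The first item is quantitatively weaker than Friedgut's bound $2^{O(K/\eps)}$ for the hypercube.

Finally, a simpler form of the argument applies to all strongly log-concave distributions, with the weights replaced by the log-Sobolev constant of the down-up walk.
See Theorem~\ref{thm:SLC}.

\subsection{Previous Work on Influence Inequalities}

The usual proofs of Theorem~\ref{thm:cube} combine hypercontractivity with the fact that derivatives commute with the noise operator.
Extensions have been found where a form of this commutation survives.
These include product spaces and graph products~\cite{BKKKL92,ST11}, Schreier graphs whose generating set is closed under conjugation~\cite{OW13,CL12}, and the junta theorem on the slice~\cite{Wim14}.
Koehler, Lifshitz, Minzer and Mossel~\cite{KLMM23} handled Markov random fields of bounded degree that have bounded marginals and satisfy a log-Sobolev inequality.
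Chen, Chen and Zhang~\cite{CCZ26} removed the degree bound under a Dobrushin-type condition, using pointwise curvature bounds.
Structure theorems in the spirit of KKL have also been studied on high dimensional expanders~\cite{BHKL22,GLL22,Hop26}.

A matroid need not have any symmetry or any lower bound on its conditional marginals, and a single exchange can alter which exchanges are available for all other elements.
What is known in this generality comes from log-concave polynomials~\cite{AOV21,BH20}: the spectral gap~\cite{ALOV24}, and the entropy contraction of Cryan, Guo and Mousa~\cite{CGM21}.
Recently Ercan~\cite{Erc26} proved the sharp log-Sobolev inequality on all basis exchange graphs, and the bound $|\delta(S)|\ge|S|\log_2(1/\mu(S))$ for $\mu(S) \le \frac12$.
These results give only constant expansion for sets of constant measure.
To our knowledge, Theorems~\ref{thm:main}--\ref{thm:junta} are new even for spanning trees.

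Our proof builds on two known ideas.
One is that Talagrand's inequality is dual to the log-Sobolev inequality, which goes back to~\cite{Tal94} and to Bobkov and Houdr\'e~\cite{BH99}.
The other is the integrated Bochner method~\cite{BCDP06}, which proves a spectral gap by expanding $\|Lg\|_2^2$ into local terms; see Chen and Liu~\cite{CL26} for down-up walks.
We keep the second-order term in this expansion, and use it in place of commutation.
The difficulty is that the walk must be weighted to have an absolute log-Sobolev constant, and then the local terms can be negative.
The key new step, Lemma~\ref{lem:dual}, repairs them using the dual matroid.
A matroid and its dual were used together for a different purpose in~\cite{AOV21}.

\section{Preliminaries}\label{sec:prelim}

We write $f\lesssim g$ if $f\le Cg$ for an absolute constant $C$.
Logarithms are natural, and $\log_+x:=\max\{0,\log x\}$.
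Expectations and norms are taken with respect to $\mu$, and $\Ent(u):=\E[u\log u]-\E[u]\log\E[u]$.
For symmetric matrices, $A\succeq0$ means that $A$ is positive semidefinite.

\medskip
{\bf Matroids:}
Let $M$ have rank $r\ge1$.
A \emph{ridge} is an independent set of size $r-1$, and the letter $R$ always denotes a ridge.
We write $X(R):=\{j \notin R : R+j\in\B\}$, so that $|X(R)|=N(R)$.
The basis exchange graph is connected.
The complements of the bases are the bases of the dual matroid.
If we prescribe for some elements whether they belong to $B$, then the remaining bases, if there are any, are the bases of a minor of $M$ once the prescribed elements are removed.

\medskip
{\bf Log-Concave Polynomials:}
A distribution $\mu$ on the $r$-subsets of $E$ is \emph{strongly log-concave} if the polynomial $\sum_B\mu(B)\prod_{e\in B}x_e$ and all of its nonzero partial derivatives, of every order, are log-concave on the positive orthant.

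\begin{fact}[\cite{AOV21,BH20}]\label{fact:SLC}
The uniform distribution on the bases of any matroid is strongly log-concave.
If $\mu$ is strongly log-concave and $|T|=r-2$, then the matrix with zero diagonal and entries $\mu(T+e+j)$, for distinct $e,j\notin T$, has at most one positive eigenvalue.
\end{fact}

{\bf Functional Inequalities:}
Let $\Var_R$ and $\Ent_R$ denote variance and entropy conditioned on $R\subseteq B$.
The next fact says that the down-up walk has spectral gap at least $1/r$, and that its down step contracts entropy by a factor $1-1/r$.

\begin{fact}[\cite{ALOV24,CGM21}]\label{fact:factor}
If $\mu$ is strongly log-concave, then every function $u$ satisfies
\[
\Var(u)\le\sum_R\Pr[R\subseteq B]\cdot\Var_R(u)
\quad\text{and}\quad
\Ent(u^2)\le\sum_R\Pr[R\subseteq B]\cdot\Ent_R(u^2).
\]
\end{fact}

We also use Rothaus's lemma~\cite{Rot85} and the variational inequality for entropy.
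They hold on any probability space, and state respectively that
\begin{align}
\Ent(u^2)&\le\Ent\big((u-\E u)^2\big)+2\Var(u),\label{e:Rothaus}\\
\E[u^2\psi]&\le\Ent(u^2)+\E[u^2]\cdot\log\E[e^\psi].\label{e:variational}
\end{align}

\section{Influence Inequalities}\label{sec:main}

To prove Theorem~\ref{thm:main}, we solve a Poisson equation $Lg=f-\E f$, integrate by parts, and show that the derivatives of $g$ have small entropy in total.

For later use we give each element $e$ a speed $s_e\in(0,1]$.
Only the junta theorem needs speeds other than $1$.
For $e\in B$, let
\[
\nabla_eg(B):=g(B)-\frac{\sum_{j\in X(B-e)}s_j\cdot g(B-e+j)}{\sum_{j\in X(B-e)}s_j},
\]
and let $\nabla_eg(B):=0$ for $e\notin B$.
Define the Laplacian and its energy by
\begin{align*}
Lg(B)&:=\sum_{e\in B}s_e\cdot w(B-e)\cdot\nabla_eg(B),\\
\D_s(g)&:=\frac1{|\B|}\sum_Rw(R)\cdot\min_{t\in\R}\sum_{j\in X(R)}s_j\big(g(R+j)-t\big)^2.
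\end{align*}
When all speeds are $1$, we have $\nabla_e=\partial_e$ and we write $\D$ for $\D_s$.

On each ridge, $\sum_{j\in X(R)}s_j\nabla_jg(R+j)=0$.
So, for any numbers $c(R)$,
\[
\E[f\cdot Lg]=\frac1{|\B|}\sum_Rw(R)\sum_{j\in X(R)}s_j\big(f(R+j)-c(R)\big)\nabla_jg(R+j).
\]
Taking $c(R)$ to be the uniform average of $f$ gives
\begin{equation}\label{e:parts}
\E[f\cdot Lg]=\sum_es_e\cdot\E[D_ef\cdot\nabla_eg].
\end{equation}
Taking $c(R)$ to be the $s$-weighted average shows that $L$ is self-adjoint, and, since $w\ge1$, that
\begin{equation}\label{e:energy}
\E[g\cdot Lg]=\D_s(g)\ge\sum_es_e\|\nabla_eg\|_2^2.
\end{equation}
By connectivity the kernel of $L$ consists of the constants.
Hence $Lg=h$ has a solution whenever $\E h=0$.

The heart of the argument is the following bound on second derivatives, which we prove in Section~\ref{sec:Bochner}.

\begin{theorem}[Bochner Inequality]\label{thm:Bochner}
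For every matroid, all speeds $s$ and every $g:\B\to\R$,
\[
\sum_{e\in E}s_e\cdot\D_s(\nabla_eg)\le\|Lg\|_2^2.
\]
\end{theorem}

We need two more lemmas.
They are of a standard type, and their proofs are in Section~\ref{sec:aux}.
The first is the reason for the weights $w$.

\begin{lemma}\label{lem:LSI}
Every $u:\B\to\R$ satisfies $\Var(u)\le\D(u)$ and $\Ent(u^2)\le2\,\D(u)$.
\end{lemma}

\begin{lemma}\label{lem:pairing}
Let $Q(v):=\|v\|_2^2+\Ent(v^2)$. Any two functions $u,v$ on a finite probability space satisfy
\[
|\E[uv]|\le3\sqrt{\Tal(u)\cdot Q(v)}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set all speeds to $1$. Let $h:=f-\E f$, and let $g$ solve $Lg=h$.
By \eqref{e:energy} and Lemma~\ref{lem:LSI},
\[
\D(g)=\E[gh]\le\sqrt{\Var(g)}\cdot\|h\|_2\le\sqrt{\D(g)}\cdot\|h\|_2,
\]
and so $\D(g)\le\|h\|_2^2$.
It follows that
\[
\sum_eQ(\partial_eg)\le\D(g)+2\sum_e\D(\partial_eg)\le3\|h\|_2^2,
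\]
where the first inequality is by \eqref{e:energy} and Lemma~\ref{lem:LSI}, and the second uses Theorem~\ref{thm:Bochner}.
Now \eqref{e:parts}, Lemma~\ref{lem:pairing} and the Cauchy-Schwarz inequality give
\[
\|h\|_2^2=\E[f\cdot Lg]=\sum_e\E[D_ef\cdot\partial_eg]
\le3\sqrt{\sum_e\Tal(D_ef)}\cdot\sqrt{3\|h\|_2^2}.
\]
Since $\|h\|_2^2=\Var(f)$, this is the claim.
\end{proof}

\subsection{The Kahn-Kalai-Linial Theorem}

Let $f=\one_S$.
For $e\in B$, let $d=N(B-e)$, and let $k$ be the number of bases containing $B-e$ on which $f$ differs from $f(B)$.
Set $k=0$ for $e \notin B$.
Then $\Inf_e(S)=\E[k]$, and $|D_ef(B)|=(1+\log d)\,k/d$ for $e\in B$.
Since $k\le d$, $1+\log d\le d$ and $(1+\log d)^2\le\frac32d$, we get
\begin{equation}\label{e:norms}
\|D_ef\|_2^2\le\tfrac32\Inf_e(S)
\quad\text{and}\quad
\|D_ef\|_1\le\Inf_e(S).
\end{equation}
The function $x^2/(1+\log(x/y))$ is increasing in both variables on $x\ge y>0$.
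If $t:=\Inf_e(S)$ lies in $(0,1]$, we may therefore raise $x=\|D_ef\|_2$ to $\sqrt{3t/2}$ and then raise $y=\|D_ef\|_1$ to $t$.
If $t>1$, we use $\Tal(D_ef)\le\|D_ef\|_2^2$.
In both cases
\begin{equation}\label{e:Tal-Inf}
\Tal(D_ef)\le\frac{3\Inf_e(S)}{1+\log_+(1/\Inf_e(S))}.
\end{equation}
With Theorem~\ref{thm:main}, this proves the inequality in Theorem~\ref{thm:KKL}.
In particular, if all influences are at most $\tau<1$, then
\begin{equation}\label{e:KKL}
\Var(\one_S)\le\frac{81\cdot I(S)}{\log(1/\tau)},
\end{equation}
which gives the first item.
For the second item, let $n=|E|$.
Either some influence is at least $n^{-1/2}\ge\frac{\log n}{n}$, or \eqref{e:KKL} applies with $\tau=n^{-1/2}$ and we divide by $n$.
For the third item, note that influences are constant on orbits.
Either one of them is at least $m^{-1/2}$, and then $I(S)\ge\sqrt m\ge\log m$, or \eqref{e:KKL} applies with $\tau=m^{-1/2}$.
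This completes the proof of Theorem~\ref{thm:KKL}.

\subsection{Juntas and Decision Trees}

On the hypercube one finds a junta by truncating the Fourier expansion.
Here we instead slow down the elements of the intended junta.
For $J\subseteq E$, write $f_J:=\E[f\mid B\cap J]$.

\begin{theorem}\label{thm:real-junta}
For every $f:\B\to\R$, every $J\subseteq E$ and every $\eta\in(0,1]$,
\[
\|f-f_J\|_2\le\sqrt{\eta\sum_{e\in J}\|D_ef\|_2^2}+\sqrt{\frac{27}{\eta}\sum_{e\notin J}\Tal(D_ef)}.
\]
\end{theorem}

\begin{proof}
Let $s_e=\eta$ for $e\in J$ and $s_e=1$ otherwise.
Let $h:=f-f_J$, and let $g$ solve $Lg=h$.

We first bound the energy of $g$.
Apply the variance inequality of Fact~\ref{fact:factor} in each minor obtained by fixing $B\cap J$, and sum over these minors.
This gives
\[
\|g-g_J\|_2^2\le\frac1{|\B|}\sum_R\min_t\sum_{j\in X(R)\setminus J}\big(g(R+j)-t\big)^2\le\D_s(g).
\]
As $h$ is orthogonal to $g_J$, we have $\D_s(g)=\E[(g-g_J)h]\le\sqrt{\D_s(g)}\,\|h\|_2$, and so $\D_s(g)\le\|h\|_2^2$.

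By \eqref{e:parts},
\[
\|h\|_2^2=\E[f\cdot Lg]=\eta\sum_{e\in J}\E[D_ef\cdot\nabla_eg]+\sum_{e\notin J}\E[D_ef\cdot\nabla_eg].
\]
By Cauchy-Schwarz and \eqref{e:energy}, the first term is at most $\big(\eta\sum_{e\in J}\|D_ef\|_2^2\big)^{1/2}\|h\|_2$.
For the second term, note that $\D\le\D_s/\eta$.
So \eqref{e:energy}, Lemma~\ref{lem:LSI} and Theorem~\ref{thm:Bochner} give
\[
\sum_{e\notin J}Q(\nabla_eg)\le\D_s(g)+\frac2\eta\sum_{e\notin J}\D_s(\nabla_eg)\le\frac3\eta\|h\|_2^2.
\]
By Lemma~\ref{lem:pairing} and Cauchy-Schwarz, the second term is at most $\big(\frac{27}\eta\sum_{e\notin J}\Tal(D_ef)\big)^{1/2}\|h\|_2$.
Dividing by $\|h\|_2$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:junta}]
Let $f=\one_S$.
We use twice that a Boolean function with mean $p$ differs from its majority value with probability $\min\{p,1-p\}\le2p(1-p)$, which is twice its variance.

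For the first item, let $J:=\{e:\Inf_e(S)\ge\tau\}$, so that $|J|\le K/\tau$.
By \eqref{e:norms}, \eqref{e:Tal-Inf} and Theorem~\ref{thm:real-junta},
\[
\|f-f_J\|_2\le\sqrt{\frac{3\eta K}2}+\sqrt{\frac{81K}{\eta\log(1/\tau)}}.
\]
Choose $\eta=\eps/(12K)$ and $\log(1/\tau)=648K/(\eta\eps)=O(K^2/\eps^2)$.
Each term is then $\sqrt{\eps/8}$, so $\|f-f_J\|_2^2\le\eps/2$.
The set $\{B:f_J(B)\ge\frac12\}$ is therefore $\eps$-close to $S$.

For the second item, let $\tau:=e^{-324K/\eps}$ and grow a tree greedily.
The bases $\B_v$ that reach a node $v$ form a minor, whose exchange graph is the subgraph induced by $\B_v$.
If some element has influence at least $\tau$ on $S\cap\B_v$ in this minor, we query it.
Otherwise $v$ is a leaf, and we label it with the majority value of $f$ on $\B_v$.

A query at $v$ separates the two ends of at least $\tau|\B_v|$ edges of $\delta(S)$ that lie inside $\B_v$, and each edge is separated at most once.
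Summing over the internal nodes, the expected number of queries is at most $|\delta(S)|/(\tau|\B|)\le K/(2\tau)$.
Let $I_v$ be the average sensitivity of $S\cap\B_v$ in the minor at a leaf $v$.
The leaves are disjoint, so $\sum_v\mu(\B_v)I_v\le K$.
Applying \eqref{e:KKL} in each leaf shows that the tree errs with probability at most $162K/\log(1/\tau)=\eps/2$.
By Markov's inequality, cutting the tree off at depth $\lceil K/(\tau\eps)\rceil=2^{O(K/\eps)}$ adds at most $\eps/2$ to the error.
\end{proof}

\subsection{Proofs of Auxiliary Lemmas}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:LSI}]
We have $\Pr[R\subseteq B]=N(R)/|\B|$, and so
\[
\D(u)=\sum_Rw(R)\cdot\Pr[R\subseteq B]\cdot\Var_R(u).
\]
The variance bound now follows from Fact~\ref{fact:factor} and $w\ge1$.
Under the uniform distribution on $d$ points, every $v$ satisfies $v^2\le d\,\E[v^2]$, and hence $\Ent(v^2)\le\log d\cdot\E[v^2]$.
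With \eqref{e:Rothaus}, this gives
\[
\Ent_R(u^2)\le(2+\log N(R))\Var_R(u)\le2w(R)\Var_R(u).
\]
The entropy bound follows from Fact~\ref{fact:factor}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pairing}]
We may assume that $u \neq 0$, and scale it so that $\|u\|_2=1$ and $\|u\|_1=e^{-\Lambda}$ with $\Lambda\ge0$.
Then $\Tal(u)=1/(1+\Lambda)$.
Let $U:=\{|u|>e^{-\Lambda/2}\}$.
Outside $U$ the function $u$ is small:
\[
\E[u^2\one_{\overline U}]\le e^{-\Lambda/2}\|u\|_1=e^{-3\Lambda/2}\le\frac1{1+\Lambda}.
\]
By Markov's inequality, $U$ has probability at most $e^{-\Lambda/2}$.
So $\psi:=\frac\Lambda2\one_U$ has $\E[e^\psi]\le2$, and \eqref{e:variational} gives $\frac\Lambda2\E[v^2\one_U]\le Q(v)$.
As $\E[v^2\one_U]\le Q(v)$ as well, we get $\E[v^2\one_U]\le3Q(v)/(1+\Lambda)$.
Applying Cauchy-Schwarz on $\overline U$ and on $U$ separately,
\[
|\E[uv]|\le(1+\sqrt3)\sqrt{\frac{Q(v)}{1+\Lambda}}.\qedhere
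\]
\end{proof}

\section{The Bochner Inequality}\label{sec:Bochner}

In this section we prove Theorem~\ref{thm:Bochner}.
When we expand $(Lg(B))^2$, the pair $e,j\in B$ contributes a term with coefficient $w(B-e)\,w(B-j)$.
We would like to collect these terms according to the set $T=B-e-j$, and to use that $M/T$ has rank two.
This fails as it stands, because the coefficient varies among the bases containing $T$; see Remark~\ref{rem:negative}.
The first lemma lets us replace the coefficient by $w(T)$, at each basis separately.

\begin{lemma}\label{lem:dual}
For every basis $B$ and all real numbers $(y_e)_{e\in B}$,
\[
\Big(\sum_{e\in B}w(B-e)\,y_e\Big)^2\ \ge\ \sum_{e\in B}w(B-e)\,y_e^2+\sum_{\substack{e,j\in B\\ e\ne j}}w(B-e-j)\,y_ey_j.
\]
\end{lemma}

\begin{proof}
Write $d_e:=N(B-e)$ and $d_{ej}:=N(B-e-j)$.
Consider the polynomial
\[
q(x):=\sum_{B'\in\B}\ \prod_{e\in B\setminus B'}x_e
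\]
in the variables $(x_e)_{e\in B}$.
It is the basis generating polynomial of the dual matroid, with the variables outside $B$ set to $1$.
By Fact~\ref{fact:SLC} it is log-concave on the positive orthant.
Since $q(0)=1$, the Hessian of $-\log q$ at the origin is positive semidefinite by continuity.

The coefficient of $x_e$ in $q$ is $d_e-1$, and there is no term $x_e^2$.
The coefficient of $x_ex_j$ counts the bases that contain $B-e-j$ and avoid both $e$ and $j$, so it is $d_{ej}-d_e-d_j+1$.
Thus the Hessian has diagonal entries $(d_e-1)^2$ and off-diagonal entries
\[
(d_e-1)(d_j-1)-(d_{ej}-d_e-d_j+1)=d_ed_j-d_{ej}.
\]
Dividing row $e$ and column $e$ by $d_e$, we obtain a matrix $\kappa\succeq0$ with
\[
\kappa_{ee}=\Big(1-\frac1{d_e}\Big)^2
\quad\text{and}\quad
\kappa_{ej}=1-\frac{d_{ej}}{d_ed_j}\quad(e\ne j).
\]
Its diagonal entries are less than $1$, and therefore all of its entries are less than $1$ in absolute value.
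By the Schur product theorem, the matrix with entries $-\log(1-\kappa_{ej})=\sum_{m\ge1}\kappa_{ej}^m/m$ is positive semidefinite.
Its diagonal entries are $\log\frac{d_e^2}{2d_e-1}\le\log d_e$, and increasing them preserves positive semidefiniteness.
So $Z\succeq0$, where
\[
Z_{ee}:=\log d_e
\quad\text{and}\quad
Z_{ej}:=\log d_e+\log d_j-\log d_{ej}\quad(e\ne j).
\]
Finally, with the convention $d_{ee}:=d_e$, we have for all $e,j\in B$ that
\[
(1+\log d_e)(1+\log d_j)-(1+\log d_{ej})=Z_{ej}+\log d_e\cdot\log d_j.
\]
The right hand side is a sum of two positive semidefinite matrices, which proves the lemma.
\end{proof}

The second lemma treats one minor of rank two.
It shows that the cross terms are not only nonnegative, but also control a second derivative.

\begin{lemma}\label{lem:rank-two}
Let $A$ be a symmetric nonnegative matrix with no zero row and at most one positive eigenvalue.
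Let $g_{ej}=g_{je}$ be real numbers, and let $G_e:=\sum_jA_{ej}g_{ej}\big/\sum_jA_{ej}$. Then
\[
\sum_{e,j}A_{ej}(g_{ej}-G_e)(g_{ej}-G_j)\ \ge\ \sum_e\min_{t\in\R}\sum_jA_{ej}(g_{ej}-G_j-t)^2.
\]
\end{lemma}

\begin{proof}
Neither side changes when a constant is added to $g$, so we may assume that $\sum_{e,j}A_{ej}g_{ej}=0$.
This says that $\one^TAG=0$.
Since $\one^TA\one>0$, we must have $G^TAG\le0$, as otherwise $A$ would be positive definite on the plane spanned by $\one$ and $G$.

Let $H_{ej}:=g_{ej}-G_e-G_j$.
By the definition of $G_e$, we have $\sum_jA_{ej}H_{ej}=-(AG)_e$.
Hence the left hand side equals
\begin{align*}
\sum_{e,j}A_{ej}(H_{ej}+G_j)(H_{ej}+G_e)
&=\sum_{e,j}A_{ej}H_{ej}^2-2G^TAG+G^TAG\\
&\ge\sum_{e,j}A_{ej}H_{ej}^2.
\end{align*}
Taking $t=G_e$ shows that the last sum is at least the right hand side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Bochner}]
Apply Lemma~\ref{lem:dual} with $y_e=s_e\nabla_eg(B)$, and sum over all bases.
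Collecting the cross terms according to the independent set $T=B-e-j$ of size $r-2$, we get
\[
|\B|\cdot\|Lg\|_2^2\ \ge\
\underbrace{\sum_B\sum_{e\in B}w(B-e)\,s_e^2\big(\nabla_eg(B)\big)^2}_{(*)}
+\underbrace{\sum_Tw(T)\cdot C_T}_{(**)},
\]
where $C_T$ is the sum of $s_es_j\nabla_eg(B)\nabla_jg(B)$ over the ordered pairs $(e,j)$ for which $B=T+e+j$ is a basis.
We must compare this with
\begin{equation}\label{e:target}
|\B|\sum_es_e\D_s(\nabla_eg)=\sum_e\sum_Rs_e\,w(R)\min_t\sum_{j\in X(R)}s_j\big(\nabla_eg(R+j)-t\big)^2.
\end{equation}
We show that $(*)$ bounds the terms with $e\notin R$, and that $(**)$ bounds the terms with $e\in R$.

Suppose that $e\notin R$.
Then $\nabla_eg(R+j)=0$ for all $j\ne e$.
Taking $t=0$, the term of $(e,R)$ in \eqref{e:target} is at most $w(R)\,s_e^2(\nabla_eg(R+e))^2$ if $R+e$ is a basis, and it is zero otherwise.
These bounds add up to $(*)$.

Now fix $T$, and consider the elements $e$ for which $T+e$ is a ridge.
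Let $A_{ej}:=s_es_j$ if $T+e+j$ is a basis, and $A_{ej}:=0$ otherwise.
This matrix has no zero row.
It is a positive diagonal rescaling of a principal submatrix of the matrix in Fact~\ref{fact:SLC}, so it has at most one positive eigenvalue.
Let $g_{ej}:=g(T+e+j)$ when $A_{ej}>0$; the other values play no role.
Then $G_j$ is the $s$-weighted average of $g$ over the bases containing $T+j$, and so
\[
\nabla_eg(T+e+j)=g_{ej}-G_j.
\]
Lemma~\ref{lem:rank-two} now reads
\[
C_T\ \ge\ \sum_es_e\min_t\sum_{j\in X(T+e)}s_j\big(\nabla_eg(T+e+j)-t\big)^2.
\]
We have $w(T)\ge w(T+e)$, and each pair $(e,R)$ with $e\in R$ arises from exactly one set, namely $T=R-e$.
So $(**)$ bounds the remaining terms of \eqref{e:target}.
\end{proof}

\subsection{Strongly Log-Concave Distributions}

Without the weights, the dual matroid is not needed and the argument applies more widely.
For a strongly log-concave distribution $\mu$, define $\partial_e$ as before, with averages taken under $\mu$.

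\begin{theorem}\label{thm:SLC}
Let $\mu$ be strongly log-concave, and suppose that $\Ent(u^2)\le C_0\sum_e\|\partial_eu\|_2^2$ for all $u$.
Then every $f$ satisfies $\Var(f)\le9(1+C_0)\sum_e\Tal(\partial_ef)$.
\end{theorem}

\begin{proof}
Take $L:=\sum_e\partial_e$, whose energy is
\[
\D_\mu(u):=\sum_e\|\partial_eu\|_2^2=\sum_R\min_t\sum_{j \notin R}\mu(R+j)\big(u(R+j)-t\big)^2.
\]
Expanding the square gives
\[
\|Lg\|_2^2=\sum_e\|\partial_eg\|_2^2+\sum_T\sum_{e\ne j}\mu(T+e+j)\,(\partial_eg\cdot\partial_jg)(T+e+j).
\]
As in the previous proof, the first sum bounds the terms of $\sum_e\D_\mu(\partial_eg)$ with $e\notin R$, by taking $t=0$.
The second sum bounds those with $e\in R$, by Lemma~\ref{lem:rank-two} with $A_{ej}=\mu(T+e+j)$.
So $\sum_e\D_\mu(\partial_eg)\le\|Lg\|_2^2$.

By Fact~\ref{fact:factor} we have $\Var\le\D_\mu$, so the equation $Lg=f-\E f$ has a solution, and this solution has $\D_\mu(g)\le\Var(f)$.
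Therefore $\sum_eQ(\partial_eg)\le(1+C_0)\Var(f)$.
Since $\Var(f)=\sum_e\E[\partial_ef\cdot\partial_eg]$, the claim follows from Lemma~\ref{lem:pairing} and Cauchy-Schwarz.
\end{proof}

For the uniform distribution on the $r$-subsets of $[n]$, with $r/n$ bounded away from $0$ and $1$, we have $C_0=O(1)$ by Lee and Yau~\cite{LY98}.
So no weights are needed on such slices, in agreement with~\cite{OW13}.

\subsection{Examples}\label{sec:examples}

\begin{remark}[Tightness]
The tribes function on the $n$-dimensional hypercube~\cite{KKL88} has constant measure, and all of its influences are $\Theta(\frac{\log n}n)$.
So the three items of Theorem~\ref{thm:KKL} are tight up to constant factors.
The same function has $K=\Theta(\log n)$, and by~\cite{OSSS05} any decision tree that approximates it within a small constant has depth $\Omega(n/\log n)$.
So the depth in Theorem~\ref{thm:junta} must be exponential in $K$.
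\end{remark}

\begin{remark}[Weights Are Necessary]\label{rem:weights}
Take the matroid whose bases are $d$ singletons, with $d$ even, and let $f$ take each of the values $\pm1$ on half of them.
Then $\Var(f)=1$ and $\|\partial_ef\|_2^2=\|\partial_ef\|_1=1/d$, so that $\sum_e\Tal(\partial_ef)=1/(1+\frac12\log d)$.
Thus Theorem~\ref{thm:main} becomes false if $w(R)$ is replaced by $o\big(\sqrt{\log N(R)}\big)$.
\end{remark}

\begin{remark}[Negative Local Terms]\label{rem:negative}
Take the spanning trees of a triangle with sides $x,y,z$, where $z$ is replaced by parallel edges $z_1,\dots,z_m$.
Let $g(\{x,z_i\})=1$, $g(\{y,z_i\})=-1$ and $g(\{x,y\})=0$.
With $\omega:=1+\log(m+1)$, a direct calculation gives
\[
\sum_{\{e,j\}\in\B}(D_eg\cdot D_jg)(\{e,j\})=\frac{m\omega}{m+1}\Big(2(1+\log2)-\frac{m\omega}{m+1}\Big),
\]
which is negative for large $m$.
So the weighted cross terms cannot be bounded one minor at a time before Lemma~\ref{lem:dual} is applied.
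\end{remark}

\subsection*{Concluding Remarks and Open Questions}

Two quantitative gaps remain.
We do not know whether the junta in Theorem~\ref{thm:junta} can be taken of size $2^{O(K/\eps)}$, or whether the weight $w$ in Theorem~\ref{thm:main} can be lowered to $\sqrt w$, which would match Remark~\ref{rem:weights}.
On the hypercube, Eldan and Gross~\cite{EG22} proved an influence inequality for the square-root boundary measured by $\varphi_{1/2}$.
It would be interesting to know whether their inequality also holds for all matroids.

\end{document}
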